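\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
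\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title[Independence of $p$ of wall-crossing functors]{Independence of $p$ of the wall-crossing functors for symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantization in characteristic $p$ produces derived equivalences between the
symplectic resolutions of a conical singularity. We show that, away from a
periodic set of walls, these equivalences depend only on an alcove, and not on
$p$ or on the quantization. Their kernels are characterized in characteristic
zero by a stability condition, which we verify by comparing the two fibres of a
Frobenius constant quantization.
\end{abstract}
\maketitle
\tableofcontents{}

\section{Introduction}

Quantization in positive characteristic has become the standard way to compare
the derived categories of two symplectic resolutions $X$ and $X'$ of a cone
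$Y$. The method grew out of the localization theorem of \cite{BMR}, and was
developed by Bezrukavnikov and Kaledin \cite{BK1,BK2,K2}. One chooses a large
prime $p$ and a parameter $\lambda\in\Pic(X)$, and quantizes both resolutions
modulo $p$. This gives two Azumaya algebras with the same global sections. For
suitable $\lambda$ their splitting bundles are tilting generators, and after
lifting them to characteristic zero one obtains an equivalence
\[
\Phi:D^{b}(\mathrm{Coh}\,X)\to D^{b}(\mathrm{Coh}\,X'),
\]
called a wall-crossing functor.

The prime is an auxiliary choice. The expectation is that $\Phi$ depends only
on the position of $\lambda/p$ relative to a periodic hyperplane arrangement,
c.f. \cite{B,K3,ABM}. This is presupposed by the conjecture of Bezrukavnikov
and Okounkov that these functors categorify the monodromy of the quantum
connection \cite{O}. It has been established where an explicit model is
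available: for the Springer resolution and Slodowy slices \cite{BR,BM}, for
hypertoric varieties \cite{MW}, and for Coulomb branches \cite{W}; see also
\cite{DK} for affine Schubert varieties of type $A$. For a general resolution,
as far as we know, it has remained open whether two primes give the same
functor, and there has been no description of its kernel which avoids
reduction mod $p$. The goal of this paper is to settle both points.

To state the result, we deform $X$ and $X'$ over a line with coordinate $t$, so
that they become isomorphic for $t\neq0$. We call this configuration a
\emph{flop}, and write $\Lambda$ for the Picard group of either total space. A
\emph{lattice} is a Cohen--Macaulay extension, across $t=0$, of the structure
sheaf of the graph of the isomorphism. In section 3 we define a locally finite,
$\Lambda$-periodic arrangement of rational hyperplanes in
$\Lambda_{\mathbb{R}}$, and for each of its alcoves a notion of stability for
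lattices. The output of the quantization procedure is recorded in section 4 as
a \emph{quantization datum}. Its \emph{slope} is the first Chern class of the
splitting bundle divided by its rank; this plays the role of $\lambda/p$.

\begin{thm}\label{main}
Fix a flop of conical symplectic resolutions and a norm on
$\Lambda_{\mathbb{R}}$. There is a constant $C$ such that the following hold.

a) For each alcove $\fa$ there is at most one $\fa$-stable lattice.

b) Let $\Phi$ be the wall-crossing functor of a quantization datum in
characteristic $p$, whose slope lies in $\fa$ at distance more than $C/p$ from
every wall. Then the $\fa$-stable lattice $\cK_{\fa}$ exists, and $\Phi$ is the
Fourier--Mukai transform with kernel $\cK_{\fa}/t\cK_{\fa}$.

In particular, $\Phi$ depends only on $\fa$.
\end{thm}

No Hamiltonian torus action or presentation as a quotient is assumed. Let us
note what is not proved here. The theorem concerns the functors. We do not show
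that the indecomposable summands of the tilting bundles are independent of $p$,
which is the stronger statement known for the Springer resolution \cite{BM}.
Also, some of our walls may be superfluous.

The main tool is an idea from Dodd's paper \cite{D} on finite $W$-algebras. A
module over a Frobenius constant quantization can be read in two ways. For
$h=0$ it is the Frobenius pushforward of a coherent sheaf, and for $h\neq0$ it
is the splitting bundle tensored with another coherent sheaf. The numerical
invariants of the two sheaves then differ by powers of $p$ which depend on the
degree. Dodd combines this with the independence of $p$ proved in \cite{BM},
and concludes that the lower terms of a Chern character vanish. We run the
comparison in the other direction, on all quotients of the kernel of $\Phi$. On
the side $h=0$ there is a lower bound for the second coefficient of the Hilbert
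polynomial which does not involve $p$. The comparison divides this bound by
$p$. What remains is stability, and independence of $p$ is the conclusion.

Two other ideas are borrowed. The uniqueness of a stable extension is Langton's
argument \cite{La}, and the passage from Frobenius to stability is modelled on
the behaviour of Higgs bundles under the Cartier transform \cite{LSZ,Lr}. We
should also point out that Cohen--Macaulay kernels for stratified Mukai flops
were found by Cautis \cite{C}, and that equivalences indexed by alcoves were
constructed for linear quotients by Halpern-Leistner and Sam \cite{HLS}.

\section{Symplectic Flops}

A conical symplectic resolution is a projective birational morphism $X\to Y$,
where $X$ is a smooth symplectic variety of dimension $2n$ over $\C$ and $Y$ is
normal and affine, together with a $\mathbb{G}_{m}$-action which contracts $Y$
to a point $0$ and scales the form with positive weight. Three standard facts
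will be used. The canonical bundle of $X$ is trivial; $H^{i}(X,\cO)=0$ for
$i>0$; and $X\to Y$ is semismall \cite{K1}. If $X'$ is a second such
resolution, the last fact shows that
\[
Z:=X\times_{Y}X'\qquad\text{has}\qquad\dim Z\leq2n.
\]

Suppose that $\cX\to\cY\leftarrow\cX'$ is a flat equivariant deformation of
$X\to Y\leftarrow X'$ over $\Spec\C[t]$, where $t$ has positive weight, and
that both maps are projective and are isomorphisms for $t\neq0$. Put
$\cU=\cY\setminus Y^{sing}$. This is an open subset of both $\cX$ and $\cX'$,
with complement of codimension at least two. So we may identify
\[
\Lambda=\Pic\cX=\Pic\cU=\Pic\cX',
\]
which is the finitely generated group $H^{2}(X,\mathbb{Z})$.

\begin{defn}
A \emph{flop} is such a deformation, together with equivariant projective
birational morphisms $\cX\to\cB\leftarrow\cX'$ over $\cY$, and a class
$L\in\Lambda$ such that $L$ is ample on $\cX/\cB$ and $L^{-1}$ is ample on
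$\cX'/\cB$.
\end{defn}

All the walls of Namikawa's arrangement \cite{N} give examples. Recall that the
universal Poisson deformation of $X$ lives over $H^{2}(X,\C)$, and that the
projective crepant resolutions of its affinization are indexed by the chambers
of a finite arrangement. Restrict them to a line through the origin which lies
in no wall. Two adjacent chambers then give a flop, with $\cB$ the contraction
attached to their common wall. Two opposite chambers give a flop with
$\cB=\cY$.

We fix a flop from now on, and write $B$ for the fibre of $\cB$ at $t=0$. For
$\nu\in\Lambda$ let $\cN_{\nu}=\nu\boxtimes\nu^{-1}$, a line bundle on
$\cX\times\cX'$, and extend this notation linearly to classes in
$\Lambda_{\mathbb{R}}$. The bundle $H=\cN_{L}$ is ample on $\cX\times_{\cB}\cX'$
relative to $\cB$.

Let $\cZ$ be the closure of $\cU$ in $\cX\times_{\cB}\cX'$, an integral scheme
of dimension $2n+1$. Let $Z_{0},\dots,Z_{s}$ be the components of the divisor
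$t=0$ in $\cZ$, with $Z_{0}$ the closure of $Y^{reg}$, and let $\mu_{i}$ be
their multiplicities. Each $Z_{i}$ has dimension $2n$, and so is an irreducible
component of $Z$. Its image $S_{i}\subseteq B$ is closed and
$\mathbb{G}_{m}$-stable, hence meets the fibre over $0\in Y$. For $i\geq1$ we
have $\dim S_{i}<2n$.

\section{Stable Lattices}

\subsection{Degrees}

Let $S$ be one of $S_{1},\dots,S_{s}$. Write $\xi$ for its generic point, and
put $e=2n-\dim S\geq1$. We regard $Z$ as a proper scheme over $B$ by way of
$X$. For a sheaf $G$ on $Z$, we denote by $G_{\xi}$ its pullback to
$Z\times_{B}\Spec\cO_{B,\xi}$. Let $\Gamma$ be the union of the fibres
$Z_{i,\xi}$ over those $i$ with $S_{i}=S$. It has pure dimension $e$, and $H$
is ample on it.

A coherent sheaf $Q$ on $Z\times_{B}\Spec\cO_{B,\xi}$ is \emph{admissible} if
it is set-theoretically supported on $\Gamma$. Its cohomology then has finite
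length over $\cO_{B,\xi}$, and we define $r(Q)$ and $\deg Q$ by
\[
P_{Q}(m)=\sum_{j}(-1)^{j}\,\mathrm{length}\,H^{j}(Q\otimes H^{m})
=r(Q)\frac{m^{e}}{e!}+\deg(Q)\frac{m^{e-1}}{(e-1)!}+\cdots.
\]
The degree is additive in exact sequences. It lies in $\frac{1}{2}\mathbb{Z}$,
because $P_{Q}$ takes integer values, and it is nonnegative if $\dim Q<e$.

Let $m_{i}(Q)$ be the length of $Q$ at the generic point of $Z_{i,\xi}$. For
$x\in\Lambda_{\mathbb{R}}$ we put
\[
\ell_{i}(x)=(\cN_{x}\cdot H^{e-1}\cdot Z_{i,\xi}),\qquad
\deg_{x}Q=\deg Q+\sum_{i}m_{i}(Q)\,\ell_{i}(x).
\]
Note that $\ell_{i}(L)>0$. If $\cG$ is a vector bundle of rank $g$ with
$c_{1}(\cG)=g\,\cN_{x}$, then Riemann--Roch gives
\begin{equation}\label{rr}
\deg(\cG\otimes Q)=g\deg_{x}Q.
\end{equation}

For a sheaf $G$ on $Z$, write $G^{D}=\mathcal{E}xt_{X\times X'}^{2n}(G,\cO)$.

\begin{lem}\label{dual}
Suppose that $G$ is pure of dimension $2n$ and that $G_{\xi}$ is admissible.
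Then $\deg_{-x}(G_{\xi}^{D})=-\deg_{x}(G_{\xi})$.
\end{lem}

\begin{proof}
The canonical bundle of $X\times X'$ is trivial. Grothendieck duality for
$Z\to B$, localized at $\xi$, therefore shows that the Hilbert polynomial of
$R\mathcal{H}om(G,\cO)_{\xi}$ is $(-1)^{e}P_{G_{\xi}}(-m)$. Since $G$ is pure,
the sheaves $\mathcal{E}xt^{j}(G,\cO)$ with $j>2n$ have dimension at most
$2n-2$, and do not affect the first two coefficients. So the degree changes
sign. The lengths $m_{i}$ are preserved.
\end{proof}

\subsection{Walls and Stability}

The \emph{walls} are the zero sets in $\Lambda_{\mathbb{R}}$ of the functions
\begin{equation}\label{wall}
x\mapsto d+\sum_{i:\,S_{i}=S}m_{i}\,\ell_{i}(x).
\end{equation}
Here $S$ runs over $S_{1},\dots,S_{s}$, $d$ runs over $\frac{1}{2}\mathbb{Z}$,
and the $m_{i}$ are integers, not all zero, with $0\leq m_{i}\leq\mu_{i}$. Only
finitely many linear parts occur. They are integral on $\Lambda$, and nonzero
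because they are positive on $L$. So the walls form a locally finite,
$\Lambda$-periodic arrangement of rational hyperplanes. The components of its
complement are the \emph{alcoves}.

\begin{defn}
A \emph{lattice} is a coherent subsheaf $\cK\subset\cO_{\cZ}[t^{-1}]$ which
equals $\cO_{\cZ}$ over $\cU$, and such that $K=\cK/t\cK$ is Cohen--Macaulay of
dimension $2n$. It is \emph{$x$-stable} if, for every $S$,
\begin{enumerate}
\item $\deg_{x}Q>0$ for each admissible quotient $Q$ of $K_{\xi}$ of dimension $e$;
\item $\deg_{-x}Q>0$ for each admissible quotient $Q$ of $K_{\xi}^{D}$ of dimension $e$.
\end{enumerate}
\end{defn}

Since $\cK$ is torsion free of rank one, both $K$ and $K^{D}$ have length
$\mu_{i}$ at the generic point of $Z_{i}$. So each number appearing in (1) and
(2) is, up to sign, the value at $x$ of one of the functions \eqref{wall}.
Stability is therefore constant on an alcove $\fa$, and we may speak of
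$\fa$-stable lattices.

\begin{prop}\label{unique}
There is at most one $x$-stable lattice.
\end{prop}

\begin{proof}
Let $\cK_{1}$ and $\cK_{2}$ be $x$-stable, and let $m\geq0$ be the least
integer with $t^{m}\cK_{1}\subseteq\cK_{2}$. By symmetry, it is enough to show
that $m=0$. Suppose that $m\geq1$. Multiplication by $t^{m}$ induces a map
$K_{1}\to K_{2}$, which is nonzero by the minimality of $m$ and vanishes over
$Y^{reg}$. Its image $G$ is a subsheaf of $K_{2}$, hence is pure. So the
support of $G$ is a union of components $Z_{i}$ with $i\geq1$. Let $S$ be
maximal among the images of these components. Then $G_{\xi}$ is an admissible
quotient of $K_{1,\xi}$ of dimension $e$, and so $\deg_{x}G_{\xi}>0$.

The inclusion $G\subseteq K_{2}$ induces a map $K_{2}^{D}\to G^{D}$, which is
surjective at the generic points of the $Z_{i}$. If $G'$ is its image, then
$(G^{D}/G')_{\xi}$ has dimension less than $e$. By the stability of $\cK_{2}$
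and lemma \ref{dual},
\[
0<\deg_{-x}G'_{\xi}\leq\deg_{-x}G_{\xi}^{D}=-\deg_{x}G_{\xi}.
\]
This is a contradiction.
\end{proof}

\begin{rem}
Consider the Mukai flop of $T^{*}\mathbb{P}^{n}$, with $L=\cO(1)$. Here $\cZ$
is smooth with canonical class $nZ_{1}$, and
$Z_{1}=\mathbb{P}^{n}\times\mathbb{P}^{n}$ has normal bundle $\cO(-1,-1)$. The
lattices are the sheaves $\cO(jZ_{1})$. The number $\deg_{x}\cO(-j,-j)$ is a
positive multiple of $x-j+\frac{n+1}{2}$, so conditions (1) and (2) together
say that $|x-j+\frac{n}{2}|<\frac{1}{2}$. The lattice $\cO(jZ_{1})$ is the
kernel attached to the tilting bundle $\cO(j-n)\oplus\dots\oplus\cO(j)$, whose
slope is the midpoint of this interval.
\end{rem}

\section{Localization In Positive Characteristic}

\subsection{The Ring of Definition}

Since $Z$ is projective over an affine scheme, $\cO_{Z}$ has a finite
filtration with quotients
\begin{equation}\label{filt}
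G_{j}=\cO_{V_{j}}\otimes N_{j},
\end{equation}
where $V_{j}\subseteq Z$ is an integral closed subscheme and $N_{j}$ is a line
bundle on $Z$. We fix one. If $V_{j}$ is one of $Z_{1},\dots,Z_{s}$, let
$c_{j}$ be the degree of $G_{j}$ at the generic point of the image of $V_{j}$
in $B$. Put $C_{0}=\sum|c_{j}|$.

We choose a subring $R\subset\C$, smooth and of finite type over $\mathbb{Z}$,
over which the flop, generators of $\Lambda$ and this filtration are defined.
After localizing $R$, we may assume the following.
\begin{itemize}
\item All the schemes above and the sheaves $G_{j}$ are flat over $R$.
\item The varieties $Z_{i}$, $S_{i}$ and $V_{j}$ have geometrically integral
fibres, and distinct ones among them remain distinct on each fibre.
\item On each geometric fibre, the statements of section 2 about smoothness,
dimensions, ampleness, canonical bundles and the cohomology of $\cO$ still
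hold, and the degrees $c_{j}$ keep their values.
\end{itemize}

Let $k$ be the algebraic closure of the residue field at a closed point of
$\Spec R$, of characteristic $p$, and let $W$ be its ring of Witt vectors. As
usual, we choose homomorphisms $R\to W\to\C$ which lift $R\to k$ and whose
composition is the inclusion. We identify a variety over $k$ with its Frobenius
twist as an abstract scheme, and write $F$ for the absolute Frobenius.

\subsection{Quantization Data}

Put $D=\Spec\cO(Y_{k})[[h]]$. For a $Y_{k}$-scheme $T$, a subscript $T$ denotes
base change from $Y_{k}$ to $T$. Recall that a vector bundle $E$ is a
\emph{tilting generator} if $\mathrm{Ext}^{>0}(E,E)=0$ and $E$ generates the
derived category. Recall also that a morphism is \emph{regular} if it is flat
with geometrically regular fibres. For instance, $D\to Y_{k}$ is regular.

\begin{defn}\label{datum}
A \emph{quantization datum} in characteristic $p$ consists of:
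\begin{enumerate}
\item locally free coherent sheaves of algebras $\cD_{h}$ on $X_{D}$ and
$\cD'_{h}$ on $X'_{D}$, whose reductions mod $h$ are $F_{*}\cO_{X_{k}}$ and
$F_{*}\cO_{X'_{k}}$;
\item an isomorphism between their $\cO(D)$-algebras of global sections which
is the identity mod $h$ (we call this common algebra $U$);
\item tilting generators $E$ on $\cX_{W}$ and $E'$ on $\cX'_{W}$, with an
isomorphism between their restrictions to $\cU_{W}$, so that
$\End(E)=\End(E')$;
\item a regular morphism $T\to D$ of affine noetherian schemes, such that $h$
is invertible on $T$ and $T$ has a point over $0\in Y_{k}$, together with
isomorphisms
\[
\cD_{h}|_{X_{T}}\cong\mathcal{E}nd(E)|_{X_{T}},\qquad
\cD'_{h}|_{X'_{T}}\cong\mathcal{E}nd(E')|_{X'_{T}}
\]
under which the identifications of global sections in (2) and (3) agree.
\end{enumerate}
The rank of $E$ is then $p^{n}$. The \emph{slope} of the datum is
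$x=p^{-n}c_{1}(E_{\C})\in\Lambda_{\mathbb{Q}}$.
\end{defn}

This is a list of what the quantization procedure provides. Let us recall
briefly where each item comes from; none of this is needed in our proofs. The
algebras in (1) are the Frobenius constant quantizations of \cite{BK2}, or the
completions of their graded versions. Item (2) says that the global sections do
not depend on the resolution. Item (4) is the Azumaya splitting near the
central fibre, with $T$ a completion or a strict henselization; see \cite{BMR}
for the Springer resolution and \cite{BV} for the Brauer class in general. The
splitting bundles are rigid, so they extend along $t$, lift to $W$, and spread
over the whole cone by means of the $\mathbb{G}_{m}$-action. When derived
localization holds they are generators, which gives (3). This is the
construction behind \cite[Theorems 1.4, 1.6 and 1.8]{K2}; see also
\cite{BM,Lo}. Changing the quantization parameter by $\lambda$ changes the
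slope by $\lambda/p$, and twisting $E$ by a line bundle translates it by an
element of $\Lambda$.

Observe that $(\cD_{h}^{op},\cD_{h}^{\prime\,op},E^{*},E^{\prime*})$ is again a
quantization datum, of slope $-x$. We call it the \emph{dual} datum.

\subsection{The Kernel is a Sheaf}

Fix a datum, and put $\mathcal{A}=\End(E)=\End(E')$. By the vanishing of higher
Ext groups, the formation of $\mathcal{A}$ commutes with base change in $W[t]$.
We define sheaves
\[
\cK=E^{*}\otimes_{\mathcal{A}}E'\ \text{ on }\ \cX_{W}\times_{\cY_{W}}\cX'_{W},
\qquad K=\cK/t\cK\ \text{ on }\ Z_{W}.
\]
Let $K^{\dagger}$ be the corresponding sheaf for the dual datum. Over $\C$ or
over $k$, write $A$ for the fibre of $\mathcal{A}$ at $t=0$. The wall-crossing
functor is
\[
\Phi=R\Hom(E|_{X},-)\otimes_{A}^{L}E'|_{X'}.
\]

\begin{lem}\label{kernel}
Over $\C$ and over $k$, the functor $\Phi$ is the Fourier--Mukai transform with
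kernel $K$. The sheaf $K$ is Cohen--Macaulay of dimension $2n$, and
$K^{D}\cong K^{\dagger}$. Moreover, $\cK_{\C}$ is a lattice.
\end{lem}

\begin{proof}
We work at $t=0$, and put $A^{e}=A\otimes A^{op}$. The kernel of $\Phi$ is the
complex $K^{L}=(E^{*}\boxtimes E')\otimes_{A^{e}}^{L}A$. It lies in degrees
$\leq0$, has $H^{0}=K$, and is supported on $Z$. The same is true of
$K^{\dagger L}$.

The bundle $E^{*}\boxtimes E'$ is a tilting generator on $X\times X'$. Under
the resulting equivalence, $R\mathcal{H}om(-,\cO)$ corresponds to
$R\Hom_{A^{e}}(-,A^{e})$, as one checks on free modules. Apply this first with
$X$ in place of $X'$. The bimodule $A$ then corresponds to $\cO_{\Delta}$,
whose dual is $\cO_{\Delta}[-2n]$. Hence $R\Hom_{A^{e}}(A,A^{e})\cong A[-2n]$.
Returning to $X'$, we get
\[
R\mathcal{H}om(K^{L},\cO)\cong K^{\dagger L}[-2n].
\]
The left side lies in degrees $\geq2n$, since $Z$ has codimension at least
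$2n$. So $K^{\dagger L}$ is a sheaf, and by symmetry so is $K^{L}$. The formula
now says that $K$ is Cohen--Macaulay with dual $K^{\dagger}$.

Finally, $K^{L}$ is the derived restriction to $t=0$ of the analogous complex
on the family. Since $H^{-1}(K^{L})=0$, the sheaf $\cK_{\C}$ has no
$t$-torsion. Over $\cU$ it is $E^{*}\otimes_{\mathcal{E}nd(E)}E=\cO$. Thus it
is a lattice.
\end{proof}

\section{Reduction Mod $p$ and Mod $h$}

Fix $S$ as in section 3. We shall follow one numerical invariant from $\C$ to
$k$, and then from $h\neq0$ to $h=0$.

Let $\cO$ be the local ring of one of the schemes $B_{\C}$, $B_{W[1/p]}$,
$B_{k}$, $B_{D}$, $B_{T}$ at a generic point of the preimage of $S$. Let
$Z_{\cO}$ be the base change of $Z\to B$ to $\Spec\cO$. The set $\Gamma$,
admissible sheaves and their degrees are defined on $Z_{\cO}$ exactly as
before. The generic points of $\Gamma$ are generic points of $Z_{\cO}$, because
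the $Z_{i}$ are components of $Z$ and the base changes from $\C$, $W[1/p]$ or
$k$ are flat. If $M$ is a coherent module over a coherent sheaf of algebras on
$Z_{\cO}$, we put
\[
\delta(M)=\inf\{\deg Q:\ Q\text{ is an admissible quotient module of }M\}.
\]
It is essential that only quotient \emph{modules} are allowed.

\begin{lem}\label{base}
Let $\cO\to\cO'$ be a flat local homomorphism between two such rings. Suppose
that $\fm\cO'=\fm'$ and that the extension of residue fields
$\kappa\subseteq\kappa'$ is separable. Then
$\delta(M\otimes_{\cO}\cO')=\delta(M)$.
\end{lem}

\begin{proof}
This is the usual descent argument for Harder--Narasimhan filtrations, c.f.
\cite[\S1.3]{HL}. Base change preserves Hilbert polynomials, which gives the
inequality $\leq$.

For the converse, let $M^{\flat}$ be the image of $M$ in the sum of its stalks
at the generic points of $\Gamma$. It is admissible. Let $Q$ be an admissible
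quotient of $M\otimes\cO'$. Dividing $Q$ by its largest subsheaf of dimension
less than $e$, which is a submodule, does not increase the degree. So we may
assume that $Q$ is a quotient of $M^{\flat}\otimes\cO'$.

The module $M^{\flat}$ is killed by some $\fm^{N}$. Choose a coefficient field
$\kappa\subseteq\cO/\fm^{N}$. By separability it extends to a coefficient field
$\kappa'\subseteq\cO'/\fm^{\prime N}$, and by flatness
$M^{\flat}\otimes\cO'=M^{\flat}\otimes_{\kappa}\kappa'$. The quotient $Q$ is
defined over the function field of a smooth $\kappa$-variety. Specializing at a
general closed point with separable residue field, we obtain a quotient of the
same degree over a finite Galois extension $\kappa''$ of $\kappa$.

The degrees of the submodules of $M^{\flat}\otimes_{\kappa}\kappa''$ are
bounded above \cite[\S1.7]{HL} and lie in $\frac{1}{2}\mathbb{Z}$, so they have
a maximum. Since
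\[
\deg(N_{1}+N_{2})+\deg(N_{1}\cap N_{2})=\deg N_{1}+\deg N_{2},
\]
there is a largest submodule of maximal degree. It is Galois invariant, so it
descends to $\kappa$. The corresponding quotient of $M^{\flat}$ has degree at
most $\deg Q$.
\end{proof}

Now let $(B_{*},u)$ be either $(B_{W},p)$ or $(B_{D},h)$, so that $u=0$ defines
$B_{k}$ in $B_{*}$. Let $\xi$ be the generic point of $S_{k}$, and let
$S_{*}\subseteq B_{*}$ be the preimage of $S$. Since $S_{k}$ is integral, the
local ring of $S_{*}$ at $\xi$ is a discrete valuation ring with uniformizer
$u$. The scheme $S_{*}$ is irreducible. For $W$ this holds by the choice of
$R$. For $D$, each component is proper over $D$, so it meets $h=0$ and
therefore contains $\xi$; and only one component does so. Let $\eta$ be the
generic point of $S_{*}$.

\begin{lem}\label{special}
For a coherent module $M$ over a coherent sheaf of algebras on $Z_{*}$, we have
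$\delta(M_{\eta})\geq\delta((M/uM)_{\xi})$.
\end{lem}

\begin{proof}
Localize over $\cO_{B_{*},\xi}$. Let $Q$ be an admissible quotient of
$M_{\eta}$, and let $\tilde{Q}$ be the image of $M$ in $Q$. It has no
$u$-torsion, and it is supported on the components $Z_{i,*}$ with $S_{i}=S$. So
$\tilde{Q}/u\tilde{Q}$ is an admissible quotient of $(M/uM)_{\xi}$. For a
finite $\cO_{B_{*},\xi}$-module $N$ supported on $S_{*}$, we have
\[
\mathrm{length}(N/uN)-\mathrm{length}(\ker(u|_{N}))=\mathrm{length}(N_{\eta}).
\]
Applying this to the groups $H^{j}(\tilde{Q}\otimes H^{m})$ shows that $Q$ and
$\tilde{Q}/u\tilde{Q}$ have the same Hilbert polynomial.
\end{proof}

\section{Frobenius and Hilbert Polynomials}

We begin at $h=0$. The first displayed formula in the next proof is the
numerical form of the scaling in \cite{D}.

\begin{lem}\label{frob}
Regard $F_{*}\cO_{Z_{k}}$ as a module over itself. Then
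\[
\delta((F_{*}\cO_{Z_{k}})_{\xi})\geq-C_{0}\,p^{2n-1}.
\]
\end{lem}

\begin{proof}
An admissible quotient module has the form $F_{*}G$, where $G$ is an admissible
quotient of $(\cO_{Z_{k}})_{\xi}$. We have $F^{*}H=H^{p}$. Further, $F_{*}$
multiplies lengths over $\cO_{B_{k},\xi}$ by
$[k(\xi):k(\xi)^{p}]=p^{2n-e}$. Hence
\[
P_{F_{*}G}(m)=p^{2n-e}P_{G}(pm),\qquad\text{and so}\qquad
\deg F_{*}G=p^{2n-1}\deg G.
\]

It remains to show that $\deg G\geq-C_{0}$. The filtration \eqref{filt} induces
a filtration on $G$, whose pieces are admissible quotients of the sheaves
$G_{j,\xi}$. A piece of dimension less than $e$ has nonnegative degree. If a
piece has dimension $e$, then $V_{j}$ contains some $Z_{i}$ with $S_{i}=S$, and
so $V_{j}=Z_{i}$. Since $G_{j}$ is a line bundle on the integral scheme
$V_{j}$, this piece is all of $G_{j,\xi}$, and its degree is $c_{j}$.
\end{proof}

\begin{prop}\label{estimate}
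Consider a quantization datum in characteristic $p$ with slope $x$. Every
admissible quotient $Q$ of $(K_{\C})_{\xi}$ satisfies
\[
\deg_{x}Q\geq-C_{0}/p.
\]
\end{prop}

\begin{proof}
Let $\cG=E\boxtimes E^{\prime*}$, restricted to $Z_{W}$. It has rank $p^{2n}$,
and over $\C$ its first Chern class is $p^{2n}\cN_{x}$. We regard
$M=\cG\otimes K$ as a module over $\mathcal{E}nd(\cG)$. Then $\cG\otimes Q$ is
an admissible quotient module of $(M_{\C})_{\xi}$. By \eqref{rr}, it suffices
to prove that $\delta(M_{\C})\geq-C_{0}p^{2n-1}$; here and below we omit the
localization at the generic point of $S$ from the notation. Lemmas \ref{base}
and \ref{special} give
\begin{equation}\label{step1}
\delta(M_{\C})=\delta(M_{W[1/p]})\geq\delta(M_{k}).
\end{equation}

Next we bring in the quantization. Consider the sheaf
\[
\cW=\cD_{h}\otimes_{U}\cD'_{h}\quad\text{on}\quad Z_{D}=X_{D}\times_{D}X'_{D},
\]
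which is a coherent module over $\cD_{h}\otimes\cD_{h}^{\prime\,op}$. Since
$H^{1}(X_{k},\cO)=0$, we have $U/hU=F_{*}\cO(Y_{k})$. So items (1) and (2) of
definition \ref{datum} give
\[
\cW/h\cW=F_{*}\cO_{X_{k}}\otimes_{F_{*}\cO(Y_{k})}F_{*}\cO_{X'_{k}}
=F_{*}\cO_{Z_{k}},
\]
and the algebra acts on this through its quotient $F_{*}\cO_{Z_{k}}$. On the
other hand,
\[
M_{k}=(E\otimes E^{*})\otimes_{A}(E'\otimes E^{\prime*})
=\mathcal{E}nd(E)\otimes_{A}\mathcal{E}nd(E').
\]
So item (4), together with flat base change for global sections, shows that
$\cW$ and $M_{k}$ become isomorphic on $Z_{T}$, compatibly with an isomorphism
of the algebras which act on them.

The scheme $S_{T}$ is not empty, because both $S_{k}$ and $T$ have points over
$0\in Y_{k}$. Let $\tau$ be one of its generic points. The morphisms
$B_{T}\to B_{D}\to B_{k}$ are regular. Hence $\tau$ lies over the generic
points $\eta$ of $S_{D}$ and $\xi$ of $S_{k}$, and both of the maps
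\[
\cO_{B_{k},\xi}\to\cO_{B_{T},\tau}\leftarrow\cO_{B_{D},\eta}
\]
satisfy the hypotheses of lemma \ref{base}. Applying that lemma twice, and then
lemmas \ref{special} and \ref{frob}, we get
\[
\delta(M_{k})=\delta(\cW_{\tau})=\delta(\cW_{\eta})
\geq\delta(F_{*}\cO_{Z_{k}})\geq-C_{0}\,p^{2n-1}.
\]
Combined with \eqref{step1}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Part a) is proposition \ref{unique}. The functions \eqref{wall} have finitely
many linear parts, all nonzero. So we may choose $C$, depending only on $C_{0}$
and the norm, such that each of these functions has absolute value greater than
$C_{0}/p$ at any point whose distance from the walls exceeds $C/p$.

Consider a datum whose slope $x\in\fa$ is such a point. By lemma \ref{kernel},
$\cK_{\C}$ is a lattice and $K_{\C}$ is the kernel of $\Phi$. Let $Q$ be an
admissible quotient of $(K_{\C})_{\xi}$ of dimension $e$. Then $\deg_{x}Q$ is
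the value at $x$ of a function \eqref{wall}, so $|\deg_{x}Q|>C_{0}/p$. By
proposition \ref{estimate} we also have $\deg_{x}Q\geq-C_{0}/p$. Hence
$\deg_{x}Q>0$, which is condition (1).

The sheaf $K_{\C}^{D}\cong K_{\C}^{\dagger}$ is the kernel of the dual datum,
whose slope is $-x$. The same argument applied to it gives condition (2). So
$\cK_{\C}$ is the $\fa$-stable lattice.
\end{proof}

\section{Applications}

The functors between arbitrary chambers of Namikawa's arrangement are built
from those for adjacent ones. Suppose that we are given quantizations and
tilting generators $E^{\theta}$ for all chambers $\theta$, with compatible
identifications, so that each adjacent pair forms a quantization datum. All the
$E^{\theta}$ have the same endomorphism algebra and the same slope $x$. The
resulting functors satisfy
$\Phi^{\theta'\theta''}\circ\Phi^{\theta\theta'}\cong\Phi^{\theta\theta''}$.
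Take the union of the arrangements attached to the adjacent pairs, and the
largest of their constants $C$. Theorem \ref{main} then gives the following.

\begin{cor}
If $x$ is at distance more than $C/p$ from the walls, all the functors
$\Phi^{\theta\theta'}$ depend only on the alcove of $x$. In particular, the
groupoid of equivalences generated by these functors and by twists by line
bundles is independent of the primes used to construct them.
\end{cor}

Uniqueness also gives rationality, and lets us return to characteristic $p$.

\begin{cor}
Let $\fa$ be an alcove for which the stable lattice exists.

a) The lattice $\cK_{\fa}$ is defined over the fraction field of $R$. It is
preserved by every automorphism of the flop which rescales $t$ and preserves
$L$ and $\fa$.

b) After localizing $R$, the lattice has a model $\cK_{\fa,R}$ with the
following property. For every datum as in theorem \ref{main} b), the
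wall-crossing functor over $k$ has kernel
$(\cK_{\fa,R}/t\cK_{\fa,R})\otimes_{R}k$.
\end{cor}

\begin{proof}
Automorphisms as in a), and automorphisms of $\C$ over $R$, take $\fa$-stable
lattices to $\fa$-stable lattices. By proposition \ref{unique} they preserve
the subsheaf $\cK_{\fa}\subset\cO_{\cZ}[t^{-1}]$. This proves a).

For b), choose a model $\cK_{\fa,R}\subset\cO_{\cZ_{R}}[t^{-1}]$ which is flat
over $R[t]$ and equals the structure sheaf over $\cU_{R}$. Let $\cK$ be the
sheaf attached to the datum. By the proof of lemma \ref{kernel}, the derived
tensor product which defines $\cK$ restricts to a sheaf on the locus $t=p=0$.
So $\cK$ is flat over $W[t]$ along this locus. The sheaves $\cK$ and
$\cK_{\fa,R}\otimes_{R}W$ agree where $t\neq0$ by construction, and where
$p\neq0$ by theorem \ref{main}. Both have depth at least two along $t=p=0$, so
they agree everywhere. Now reduce modulo $(t,p)$.
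\end{proof}

\end{document}
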